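\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dd}{{\textup d}}
\newcommand{\BB}{{\cal B}}
\newcommand{\CC}{{\cal C}}
\newcommand{\EE}{{\cal E}}
\newcommand{\FF}{{\cal F}}
\newcommand{\GG}{{\cal G}}
\newcommand{\HH}{{\cal H}}
\newcommand{\KK}{{\cal K}}
\newcommand{\PP}{{\cal P}}
\newcommand{\RR}{{\cal R}}
\newcommand{\VV}{{\cal V}}
\newcommand{\YY}{{\cal Y}}
\newcommand{\ZZ}{{\cal Z}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ree}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

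\begin{document}
\title{Global exponential stabilisation for the Navier--Stokes system with a localised control independent of the initial state}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 2D and 3D Navier--Stokes system in a bounded domain, with an arbitrary smooth force and a control acting on an arbitrarily small part of the boundary. The no-slip condition holds on the rest. We prove that there is one bounded smooth control, fixed in advance and using no information about the flow, under which all Leray--Hopf solutions converge to the same regular trajectory at a prescribed exponential rate. If the force is stationary or periodic, the control and the trajectory are periodic. We also show that a single control can bring a whole ball of initial states arbitrarily close to a given target in an arbitrarily short time.
\end{abstract}

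\tableofcontents

\setcounter{section}{-1}

\section{Introduction}
Consider the Navier--Stokes system in a bounded connected domain $D\subset\R^d$, $d=2,3$, with smooth boundary:
\begin{align}
\p_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p&=h(t,x),\qquad \diver u=0,\label{ns}\\
u\bigr|_{\p D}&=g(t,x).\label{bc}
\end{align}
The viscosity $\nu>0$ and the force~$h$ are given. The control~$g$ must vanish outside a non-empty open set $\Gamma\subset\p D$, so that the fluid sticks to the rest of the wall. We ask what such a control can achieve when nothing is known about the initial state.

Our starting point is Shirikyan's paper~\cite{Shi} on the viscous Burgers equation. It shows that a localised control stabilises any solution exponentially to a given trajectory, while approximate controllability to arbitrary targets fails. The stabilisation rests on a special feature of scalar equations: whatever the force, the $L^1$~distance between two solutions cannot grow. Djurdjevac and Shirikyan~\cite{DS} extended the method to multidimensional conservation laws and observed that it is unlikely to apply to the Navier--Stokes system. At large Reynolds number, two solutions of~\eqref{ns} need not approach each other at all. The literature on this system offers two main types of results.

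\medskip
{\bf Controllability.} {\sl An initial state close to a regular trajectory can be steered exactly to it~\cite{FI,FGIP}. Global results were obtained with a control on the whole boundary~\cite{FI}, with the Navier slip condition~\cite{Cor,CMS}, and, for no-slip walls in a rectangle, with an additional small distributed force~\cite{CMSZ}.}

\smallskip
{\bf Feedback stabilisation.} {\sl Regular stationary solutions and trajectories can be locally stabilised by a localised control that is a function of the current state~\cite{Fur,Ray,BRS}.}

\medskip
\noindent
In all these results, the control is computed from the state that it is meant to steer. This leaves two questions:
\begin{itemize}
\item can {\it one and the same control\/} make all solutions converge to each other?
\item can {\it one and the same control\/} bring a large set of initial states close to a target?
\end{itemize}
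For a linear equation, the control has no effect on the difference of two solutions, so any positive answer must come from the nonlinearity. Controllability of each individual state does not help either, since a control adapted to one state may amplify the distance to its neighbours enormously. We show that both answers are positive.\footnote{The spaces are defined in the Notation, and the classes of solutions in Section~\ref{s1}.}

\medskip
{\bf Main Theorem.}
{\it Let $d=2$ or~$3$, let $\nu>0$ and $h\in C_b^\infty(\R_+\times\overline D)$, and let $\Gamma\subset\p D$ be any non-empty open set.
\begin{itemize}
\item[\bf(a)]
For any $\gamma>0$, there are a control $g\in C_b^\infty(\R_+\times\p D)$ supported in $\R_+\times\Gamma$, a strong solution~$\hat u$ of~\eqref{ns}, \eqref{bc} bounded in~$H^1$, and numbers $C,m>0$ such that every Leray--Hopf solution~$u$ with the same control satisfies
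\begin{equation}\label{main}
\|u(t)-\hat u(t)\|\le C\bigl(1+\|u(0)\|\bigr)^m e^{-\gamma t}\|u(0)-\hat u(0)\|,\quad t\ge0.
\end{equation}
If $h$ is independent of time or periodic in time, then~$g$ and~$\hat u$ can be chosen periodic.
\item[\bf(b)]
For any $T,R,\e>0$ and $u_1\in H$, there is a control $g\in C_0^\infty((0,T)\times\Gamma)$ such that every Leray--Hopf solution with $\|u(0)\|\le R$ satisfies $\|u(T)-u_1\|\le\e$.
\end{itemize}}

\smallskip
Thus, for a stationary force and at any Reynolds number, periodic blowing and suction on a small piece of the wall reduces the whole dynamics to one globally attracting periodic orbit. In dimension three, every Leray--Hopf solution then becomes regular after a finite time (Remark~\ref{r-reg}). For a single initial state, assertion~(b) reduces to the approximate controllability asked about by J.-L.~Lions~\cite{Lio}. Our subject is the independence of the control from the state, and no controllability result for the nonlinear system is used. The theorem is qualitative: the control is very large, it does not decay, and~$\hat u$ is produced by the construction.

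The mechanism is as follows. The control generates a fast potential oscillation. On average, this oscillation transports vorticity with an additional velocity~$S$, the Stokes drift. The mean flow~$v$ then enters the energy balance for the difference of two solutions only through the sum $v+S$. We show that~$S$ can be prescribed almost freely while the oscillation stays small on the wall, and we choose it so as to cancel~$v$. What remains of~$v$ is a Coriolis force. It produces no energy, and when it is strong it accelerates dissipation.

Several ingredients are borrowed. Stabilisation by oscillations, without measurements, is Meerkov's principle of vibrational control~\cite{Mee}. Its use against turbulence, with travelling waves on entire channel walls, has been explored by perturbative and numerical methods; see~\cite{MJ}. The closest rigorous results that we know concern random transport terms added to the equation throughout the domain, which improve its regularity properties with high probability~\cite{FL,Agr}. The averaged system is that of Craik and Leibovich~\cite{CL}, and the streaming created by an oscillating boundary layer is classical~\cite{LH}; a formal derivation of both for vibrating walls is given in~\cite{IM}. Potential flows are a basic tool of Coron's return method~\cite{Cor}. Our density result for drifts adapts the approach of~\cite{DKSU} to the linearised Calder\'on problem. The acceleration of decay follows the spectral idea of~\cite{CKRZ}, in the resolvent form familiar from~\cite{BZ}.

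\smallskip
Section~\ref{s1} states a contraction theorem on a finite time interval, deduces the Main Theorem from it, and describes the steps of its proof. Section~\ref{s2} collects preliminary facts. The proofs are in Section~\ref{s3}, apart from three linear lemmas treated in the Appendix.

\subsubsection*{Notation}
We write $J_T=[0,T]$ and $\rho(x)=\dist(x,\p D)$. Shrinking~$\Gamma$, we assume that it lies in one connected component of~$\p D$. For $d=2$, vector fields are regarded as horizontal fields in~$\R^3$ independent of~$x_3$, so that vorticities and vector potentials are vertical.

\smallskip
\noindent
$\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and scalar product of~$L^2(D)$, and $\|\cdot\|_s$ is the norm of~$H^s(D)$. The space~$C_b^\infty$ consists of smooth functions all of whose derivatives are bounded.

\smallskip
\noindent
$\VV$ is the space of smooth divergence-free fields with compact support in~$D$, and~$H$ and~$V$ are its closures in~$L^2$ and~$H^1$. We denote by~$\Pi$ the Leray projection, by~$A$ the Stokes operator, and by~$\lambda_1$ its first eigenvalue.

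\smallskip
\noindent
$\YY_T=L^2(J_T,H^2)\cap W^{1,2}(J_T,L^2)$. This space is embedded in $C(J_T,H^1)$.

\smallskip
\noindent
$\GG_T(\Gamma)$ is the space of fields in $C_0^\infty((0,T)\times\Gamma)$ with zero flux at each time.

\smallskip
\noindent
$B(a,b)=(a\cdot\nabla)b$, \ $[a,b]=B(a,b)-B(b,a)$, \ and $K_av=\curl v\times a$.

\smallskip
\noindent
$\langle f\rangle$ is the mean of a $2\pi$-periodic function of~$\theta$. If $\langle f\rangle=0$, then $\p_\theta^{-1}f$ is its primitive with zero mean.

\smallskip
\noindent
$\|a\|_*$ is the least constant such that $\|\,|a|\varphi\|\le\|a\|_*\|\nabla\varphi\|$ for all $\varphi\in H_0^1$. By the Sobolev and Hardy inequalities, $\|a\|_*\le C\min(\|a\|_{L^3},\|\rho a\|_{L^\infty})$.

\section{Contraction of a ball by a single control}
\label{s1}
Set $\RR(u)=\p_tu+B(u,u)-\nu\Delta u-h$. A solution is {\it strong\/} if it belongs to~$\YY_T$ on each finite interval under consideration. Let $\hat u\in\YY_T$ be any divergence-free field with boundary value~$g$. For $w=u-\hat u$ and $f=-\RR(\hat u)$, the equation and the energy inequality read
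\begin{gather}
\p_tw+\nu Aw+\Pi\bigl(B(\hat u,w)+B(w,\hat u)+B(w,w)\bigr)=\Pi f,\label{pert}\\
\tfrac12\|w(t)\|^2+\int_s^t\Bigl(\nu\|\nabla w\|^2+(B(w,\hat u),w)-(f,w)\Bigr)\le\tfrac12\|w(s)\|^2.\label{ener}
\end{gather}
We call~$u$ a {\it Leray--Hopf solution\/} if $w\in L^\infty(J_T,H)\cap L^2(J_T,V)$ is weakly continuous in~$H$, solves~\eqref{pert} in~$V'$, and satisfies~\eqref{ener} for $s=0$, for almost every $s>0$, and for all $t\ge s$. Such solutions exist for any $u(0)\in H$. By the usual weak--strong argument, the definition does not depend on~$\hat u$; see~\cite{Soh,Tem}.

To remove the exceptional set of times, we denote by $\|w(t)\|_-$ the essential limit of $\|w(s)\|$ as $s\uparrow t$, and set $\|w(0)\|_-=\|w(0)\|$. Then $\|w\|_-\ge\|w\|$, with equality almost everywhere, and~\eqref{ener} holds for all $s\le t$ with $\|w(t)\|_-$ and~$\|w(s)\|_-$ in the endpoint terms. Any weak solution of~\eqref{pert} on an interval, equipped with a function~$\|w\|_-$ having these properties, is called a {\it perturbation of~$\hat u$ with source~$f$}. If no source is mentioned, then $f=0$. The reader interested in $d=2$ can ignore the subscript.

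\begin{theorem}\label{t1}
Let $T,R,\e>0$, $h\in C^\infty(J_T\times\overline D)$, and $\hat u_0,u_1\in V$. There are a control $g\in\GG_T(\Gamma)$ and a neighbourhood~$O$ of $(\hat u_0,h)$ in $V\times L^2(J_T\times D)$ with the following property. For any initial state and force in~$O$, problem~\eqref{ns}, \eqref{bc} has a strong solution~$\hat u$ such that $\|\hat u(T)-u_1\|_1<\e$, and every perturbation~$w$ of~$\hat u$ with $\|w(0)\|_-\le R$ satisfies
\begin{equation}\label{contr}
\|w(T)\|_-\le\e\,\|w(0)\|_-.
\end{equation}
\end{theorem}

Assertion~(b) of the Main Theorem follows by taking $\hat u_0=0$ and using the density of~$V$ in~$H$. For~(a), we must also deal with solutions that start outside the ball of radius~$R$. This is done by alternating controls of two different strengths.

\begin{proof}[Proof of assertion~{\rm(a)}]
Assume that $e^{-\gamma}\le\frac12$. We use time steps of length~$1$; if~$h$ is periodic, we use its period instead. Let~$\HH$ be the closure of $\{h(n+\cdot),n\ge0\}$ in $C^\infty(J_1\times\overline D)$, which is compact. Choose $\tau>0$ so small that, for $g=0$ and any force in~$\HH$, the unit ball of~$V$ gives rise to strong solutions on $[1-\tau,1]$ whose perturbations grow by a factor of at most~$2$ (see Section~\ref{s2.1}). The values of these solutions at $t=1$ lie in a closed ball~$\KK$ of $V\cap H^2$, which is compact in~$V$.

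Given $R\ge1$, we apply Theorem~\ref{t1} on $J_{1-\tau}$, with $u_1=0$, at each point of $\KK\times\HH$. This yields a finite open cover of $\KK\times\HH$ and a corresponding finite family $\FF(R)\subset\GG_1(\Gamma)$. For data in a set of the cover, the associated control produces a strong solution, bounded in~$\YY_1$, such that $\hat u(1)\in\KK$ and
\begin{equation}\label{step}
\|w(1)\|_-\le e^{-\gamma}R^{-1}\|w(0)\|_-\quad\mbox{whenever }\|w(0)\|_-\le R.
\end{equation}
By Lemma~\ref{l-abs} below, every Leray--Hopf solution satisfies
\begin{equation}\label{abs}
\|u(n+1)\|_-\le q\,\|u(n)\|_-+K(R),\qquad q=e^{-\nu\lambda_1/2},
\end{equation}
on any step where a control from~$\FF(R)$ is used. Put
$$
K_0=\frac{K(1)}{1-q},\qquad R_1=1+K_0+\max_{a\in\KK}\|a\|,\qquad K_1=\frac{K_0+K(R_1)}{1-q},
$$
and choose~$N$ such that $q^N(K_1+1)\le1$. We divide time into blocks of $N+1$ steps, using~$\FF(1)$ on the first~$N$ steps and~$\FF(R_1)$ on the last one. Starting from any $\hat u(0)\in\KK$, we select on each step a control adapted to $(\hat u(n),h(n+\cdot))$. This defines~$\hat u$ and~$g$. The control is made of finitely many smooth pieces, so it belongs to~$C_b^\infty$.

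Now let~$u$ be any Leray--Hopf solution and $w=u-\hat u$. By~\eqref{abs}, at the beginning of block number $j\ge0$ we have $\|u\|_-\le q^j\|u(0)\|+K_1$. Take the first~$j$ with $q^j\|u(0)\|\le1$. After~$N$ more steps, $\|u\|_-\le1+K_0$, and hence $\|w\|_-\le R_1$. By~\eqref{step}, we get $\|w\|_-\le1$ at the end of the block, which is a time $t_*\le C\log(2+\|u(0)\|)$. From then on, each step multiplies~$\|w\|_-$ by at most~$e^{-\gamma}$. Before~$t_*$, and within each step, $\|w\|_-$ grows at most exponentially by~\eqref{ws}. This proves~\eqref{main}.

Suppose finally that~$h$ is periodic, so that~$\HH$ is one point. The topologies of~$H$ and~$V$ coincide on~$\KK$. Hence there is $\varkappa\in(0,\frac12)$ such that each set $\KK_a=\{a'\in\KK:\|a'-a\|\le\varkappa\}$, $a\in\KK$, lies in one element of each of the two covers. Select the controls according to these elements, with $a=\hat u(n)$. By~\eqref{step}, the $n$th step then maps $\KK_{\hat u(n)}$ to $\KK_{\hat u(n+1)}$ with Lipschitz constant at most~$\frac12$. By compactness, there are multiples $n<n'$ of $N+1$ with $\|\hat u(n)-\hat u(n')\|\le\varkappa/2$. The evolution from~$n$ to~$n'$ is a contraction of~$\KK_{\hat u(n)}$ into itself. We take its fixed point as the new initial state and repeat the controls used on $[n,n']$ periodically. The proof of~\eqref{main} is unchanged.
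\end{proof}

\begin{remark}\label{r-reg}
Inequalities~\eqref{main} and~\eqref{ener} give $\int_t^{t+1}\|\nabla w\|^2\to0$. Thus every late unit interval contains times at which~$u$ is very close to~$\hat u$ in~$H^1$. By the stability of strong solutions and weak--strong uniqueness, $u$~is strong for all large~$t$.
\end{remark}

The proof of Theorem~\ref{t1} has five steps, which we describe here and carry out in Section~\ref{s3}. Fix a non-empty open set $\Gamma_0\Subset\Gamma$ and put $\Sigma=\p D\setminus\Gamma_0$.

\subsubsection*{Step~1: Waves and their drift}
Let~$\EE$ be the space of fields $\xi=\nabla\phi$, where $\phi\in C^\infty(\overline D)$ is harmonic and has zero normal derivative on~$\Sigma$. Set $|\xi|_\Sigma=\max_{|\alpha|\le4}\sup_\Sigma|\p^\alpha\xi|$. A {\it wave\/} on~$J_T$ is a finite sum
$$
U(t,\theta,x)=\sum_{j\ge1}2^j\bigl(\xi_j(t,x)\cos4^j\theta+\eta_j(t,x)\sin4^j\theta\bigr),
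$$
where $\xi_j,\eta_j$ are smooth, take values in~$\EE$, and vanish for~$t$ near~$0$ and~$T$. Its size on the wall and its {\it drift\/} are defined by
$$
|U|_\Sigma^2=\sup_t\sum_j\sum_{i=0,1}\bigl(|\p_t^i\xi_j|_\Sigma^2+|\p_t^i\eta_j|_\Sigma^2\bigr),\qquad S=\frac12\sum_j[\xi_j,\eta_j].
$$
Throughout, $Y=\p_\theta^{-1}U$, so that $S=\frac12\langle[Y,U]\rangle$. Let~$\ZZ$ be the space of fields in~$L^6(D)$ that are orthogonal to all curl-free fields in~$L^{6/5}(D)$. Any element of~$\ZZ$ is nearly a drift, and this can be achieved with fields that are small on the wall.

\begin{proposition}\label{p-dens}
For any $S_0\in\ZZ$ and $\kappa>0$, there are finitely many $\xi_j,\eta_j\in\EE$ such that
$$
\Bigl\|S_0-\frac12\sum_j[\xi_j,\eta_j]\Bigr\|_{L^6}\le\kappa,\qquad\sum_j\bigl(|\xi_j|_\Sigma^2+|\eta_j|_\Sigma^2\bigr)\le\kappa.
$$
\end{proposition}

\subsubsection*{Step~2: The averaged system}
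From now on, $\delta>0$ is a small parameter, and functions of~$\theta$ are evaluated at $\theta=t/\delta^2$. A flow whose leading term is $\delta^{-1}U$ has a mean part governed by the Craik--Leibovich system
\begin{equation}\label{cl}
\p_tv+K_{v+S}\,v-\nu\Delta v+\nabla p=h,\quad\diver v=0,\quad v\bigr|_{\p D}=g_0+\sigma,
\end{equation}
where $g_0\in\GG_T(\Gamma_0)$ and~$\sigma$ is a slip created by the boundary layer.

\begin{proposition}\label{p-exp}
To any wave~$U$ there corresponds a smooth divergence-free field~$\sigma(t,x)$, tangent to~$\p D$ and vanishing for~$t$ near~$0$ and~$T$, such that $\|\sigma\|_{\YY_T}\le C_1|U|_\Sigma^2$ and the following holds. For any smooth solution~$v$ of~\eqref{cl} and any $\delta\in(0,1)$, there is a smooth divergence-free field
\begin{equation}\label{form}
u^\delta=\delta^{-1}U+U_1+v+\ell
\end{equation}
with boundary value in~$\GG_T(\Gamma)$ such that $u^\delta(0)=v(0)$, $\|u^\delta(T)-v(T)\|_1\le C\delta$, and, uniformly in~$t$,
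\begin{equation}\label{res}
\|\ell\|_*\le C_1|U|_\Sigma+C\delta,\qquad\|u^\delta\|_{C^1(\overline D)}\le C\delta^{-2},\qquad\|\Pi\RR(u^\delta)\|\le C\delta^4.
\end{equation}
Here $U_1(t,\theta,x)$ is a smooth harmonic gradient that is independent of~$\delta$ and is a trigonometric polynomial in~$\theta$ with $\langle U_1\rangle=0$. The number~$C_1$ does not depend on~$U$ and~$v$, and~$C$ does not depend on~$\delta$.
\end{proposition}

\subsubsection*{Step~3: Cancellation of the mean velocity}
If $S=-v$, then~\eqref{cl} is the Stokes system. The next result says that any controlled Stokes flow is close to a mean flow for which $v+S$ is small.

\begin{proposition}\label{p-mean}
Let $\bar v\in\YY_T$ solve the Stokes system with a smooth force~$h$ and boundary value $g_0\in\GG_T(\Gamma_0)$. Assume that the local solution of~\eqref{ns} with $g=0$ issued from $\bar v(0)\in V$ is smooth up to $t=0$. Let $I\subset(0,T/2]$ be compact, let $\tau\in(0,T/4)$ be such that $g_0=0$ on $[T-2\tau,T]$, and let $\kappa>0$. Then there are $T'\in[T-\tau,T]$, a wave~$U$ on~$J_{T'}$, and a smooth solution~$v$ of~\eqref{cl} on~$J_{T'}$ such that $v(0)=\bar v(0)$ and
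\begin{gather}
|U|_\Sigma+\sup_t\|v-\bar v\|+\|v(T')-\bar v(T')\|_1\le\kappa,\label{close}\\
v+S=W'+W'',\qquad\sup_t\|W'\|_*\le\kappa,\qquad\|W''\|_{L^4(J_{T'},L^6)}\le1,\label{split}
\end{gather}
with $W''(t)=0$ for $t\in I$.
\end{proposition}

\subsubsection*{Step~4: Main auxiliary result}
The flow~\eqref{form} has a strain of order at least~$\delta^{-1}$, and~$v$ may be as large as we please. Nevertheless, large perturbations obey an estimate whose constant depends on neither of them.

\begin{proposition}\label{p-en}
There is $C_0=C_0(D,\nu)\ge1$ with the following property. Let~$U$ be a wave on~$J_T$, let~$U_1$ be as in Proposition~\ref{p-exp}, and let~$v$ be a smooth divergence-free field satisfying~\eqref{split} on~$J_T$ with $\kappa=\nu/8$. Given $R>0$, let~$\delta$ be sufficiently small, and let $\hat u\in\YY_T$ be any divergence-free field of the form~\eqref{form} with $\sup_t\|\ell\|_*\le\nu/8$. Then every perturbation~$w$ of~$\hat u$ with source~$f$ on $[s,t]\subset J_T$ satisfies
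\begin{equation}\label{key}
\|w(t)\|_-^2+\int_s^t\|\nabla w\|^2\le C_0\Bigl(\|w(s)\|_-^2+\int_s^t\|f\|^2\Bigr),
\end{equation}
provided that the expression in brackets does not exceed~$R^2$.
\end{proposition}

\subsubsection*{Step~5: Acceleration by a Coriolis force}
The averaged equation for~$w$ contains the skew-symmetric term $\curl v\times w$. We choose~$\bar v$ so that, during a fixed fraction of the time, $\curl v$ is weakly close to a large constant if $d=3$, and to a large linear function if $d=2$. The corresponding operator has no eigenfunction vanishing on~$\p D$. It follows that $\int\|w\|^2$ is much smaller than $\int\|\nabla w\|^2$ on that set of times, and~\eqref{key} turns this into~\eqref{contr}.

\section{Preliminaries on the Navier--Stokes system}
\label{s2}

\subsection{Strong solutions}
\label{s2.1}
We use the following classical facts~\cite{Tem,Soh}. Strong solutions with initial state in~$V$ exist locally, uniformly for bounded data, and can be continued while their $H^1$~norm is bounded. For a fixed smooth~$g$, the set of pairs (initial state, force) in $V\times L^2$ giving a strong solution on~$J_T$ is open, and the solution depends continuously on them in~$\YY_T$. If the force and the boundary value are smooth, then the solution is smooth for $t>0$. The same is true for~\eqref{cl} with a smooth~$S$.

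For $a\in H^1$ and $w,\varphi\in V$, we have $(B(w,a),\varphi)=-(B(w,\varphi),a)$. Hence
\begin{gather}
|(B(a,w),\varphi)|,\ |(B(w,a),\varphi)|\le\|a\|_*\|\nabla w\|\,\|\nabla\varphi\|,\label{mult}\\
|(B(w,w),a)|\le C\|a\|_{L^6}\|w\|^{1/2}\|\nabla w\|^{3/2}\le\tfrac\nu8\|\nabla w\|^2+C\|a\|_{L^6}^4\|w\|^2.\label{ser}
\end{gather}
In particular, any perturbation of $\hat u\in\YY_T$ satisfies
\begin{equation}\label{ws}
\|w(t)\|_-\le\exp\Bigl(C\int_s^t\|\hat u\|_{L^6}^4\Bigr)\|w(s)\|_-.
\end{equation}
Since $\|\nabla v\|_{L^3}\le C\|v\|_1^{1/2}\|v\|_2^{1/2}$, we also have
\begin{equation}\label{bil}
\|K_av\|_{L^2(J_T\times D)}\le C\|a\|_{L^4(J_T,L^6)}\|v\|_{\YY_T}.
\end{equation}

\subsection{Vector identities}
We write $\equiv$ for equality modulo gradients. For divergence-free fields,
\begin{equation}\label{id1}
[a,b]=\curl(b\times a),\qquad B(a,b)+B(b,a)\equiv K_ab+K_ba,
\end{equation}
and, for $\varphi\in\VV$ and any smooth field~$v$,
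\begin{equation}\label{id2}
(K_av,\varphi)=(v,[\varphi,a]),\qquad(K_a\varphi,\varphi)=(B(\varphi,a),\varphi).
\end{equation}
The operator~$K_a$ annihilates gradients. Modulo gradients, it is the Lie derivative of one-forms along~$a$, so that $K_aK_bv-K_bK_av\equiv K_{[a,b]}v$. If~$v$ and~$\varphi$ do not depend on~$\theta$, then $\p_\theta(K_YK_Yv)$ and $\p_\theta[Y,[Y,\varphi]]$ have zero mean. Using also the Jacobi identity, we obtain
\begin{equation}\label{id3}
\langle K_YK_Uv\rangle=-\langle K_UK_Yv\rangle\equiv K_Sv,\qquad-\langle[U,[Y,\varphi]]\rangle=[S,\varphi].
\end{equation}

\subsection{Hopf's extension}
\label{s2.3}
Let $a\in H^1$ be divergence-free, with zero flux through each component of~$\p D$. Then $a=\curl\Psi a$, where~$\Psi$ is a linear operator bounded from~$H^k$ to~$H^{k+1}$ for $k\ge1$; see~\cite[Section~I.3]{GR}. For any $\e>0$, there is a smooth function $0\le\chi_\e\le1$, equal to~$1$ near~$\p D$ and supported in $\{\rho\le\e\}$, such that $\rho|\nabla\chi_\e|\le\e$; see~\cite[Section~II.1]{Tem}. Then
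$$
\|\curl(\chi_\e\Psi a)\|_*\le C\bigl(\|\chi_\e a\|_{L^3}+\e\|\Psi a\|_{L^\infty}\bigr)\le C\e^{1/6}\|a\|_1.
$$
Thus, for any $\kappa>0$, there is an operator $E_\kappa a=\curl(\chi_\e\Psi a)$, bounded in each~$H^k$, $k\ge1$, such that
\begin{equation}\label{hopf}
E_\kappa a=a\mbox{ near }\p D,\qquad\|E_\kappa a\|_*\le\kappa\|a\|_1,\qquad a-E_\kappa a\in\ZZ.
\end{equation}
The last inclusion holds because $a-E_\kappa a$ is the curl of a compactly supported field in~$H^2$.

The curl-free elements of~$H$ form a finite-dimensional space of smooth fields~\cite[Appendix~I]{Tem}. Let~$\PP$ be the orthogonal projection onto it. By the Helmholtz decomposition, any curl-free field in~$L^{6/5}$ is the sum of such an element and a gradient. Hence
\begin{equation}\label{flux}
a-\PP a\in\ZZ\quad\mbox{for }a\in V.
\end{equation}

\begin{lemma}\label{l-abs}
Let $g\in\GG_1(\Gamma)$, and let~$h$ vary in a bounded subset of $L^2(J_1\times D)$. There is $K>0$ such that, if a Leray--Hopf solution is driven on $[n,n+1]$ by the translates of~$g$ and~$h$, then $\|u(n+1)\|_-\le e^{-\nu\lambda_1/2}\|u(n)\|_-+K$.
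\end{lemma}

\begin{proof}
Apply~$E_\kappa$ to a smooth divergence-free extension of~$g$ that vanishes near the ends of the time interval. For small~$\kappa$, we get an extension~$G$ with $\|G\|_*\le\nu/4$. Inequalities~\eqref{ener} and~\eqref{mult} for $w=u-G$ give $\frac{\dd}{\dd t}\|w\|_-^2+\nu\lambda_1\|w\|_-^2\le C\|\RR(G)\|^2$, and Gronwall's lemma completes the proof.
\end{proof}

\subsection{Two linear results}
The following lemmas are proved in the Appendix. The first one is classical.

\begin{lemma}\label{l-st}
For any $T>0$, any force in~$L^2$, and any initial state in~$V$, the states reached at time~$T$ by the Stokes system with boundary values in~$\GG_T(\Gamma_0)$ are dense in~$V$.
\end{lemma}

Define $\zeta\in H$ by $\zeta=\Pi(0,x_1,0)$ if $d=3$ and by $\zeta=\Pi(0,x_1^2/2)$ if $d=2$. Thus $\curl\zeta=e_3$ and $\curl\zeta=x_1e_3$, respectively. Put $Lw=\curl\zeta\times w$, and fix an orthonormal basis $\{\varphi_j\}\subset\VV$ of~$H$.

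\begin{lemma}\label{l-res}
For any $M>0$, there is an integer~$N$ such that, for all $\omega\in\R$ and all~$w$ in the complexification of~$V$,
\begin{equation}\label{hautus}
M\|w\|^2\le\|\nabla w\|^2+N\sum_{j=1}^N|(Lw+i\omega w,\varphi_j)|^2.
\end{equation}
\end{lemma}

\section{Proof of the main results}
\label{s3}

\subsection{Density of drifts}
We prove Proposition~\ref{p-dens}.

\smallskip
{\it Step~1: Duality}. The sums $\frac12\sum[\xi_j,\eta_j]$ with $\sum(|\xi_j|_\Sigma^2+|\eta_j|_\Sigma^2)\le\kappa$ form a convex symmetric subset of~$L^6$. If~$S_0$ is not in its closure, there is $\mu\in L^{6/5}$ that is bounded on this set and satisfies $(\mu,S_0)\ne0$. By homogeneity,
\begin{equation}\label{dual}
|(\mu,[\xi,\eta])|\le C|\xi|_\Sigma|\eta|_\Sigma\quad\mbox{for }\xi,\eta\in\EE.
\end{equation}
Since $S_0\in\ZZ$, we shall reach a contradiction by proving that $\curl\mu=0$ in~$D$. Extend~$\mu$ by zero and set $q=\curl\mu$, a distribution on~$\R^d$ supported in~$\overline D$. The form
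$$
\BB(\phi_1,\phi_2)=(q,\nabla\phi_1\times\nabla\phi_2)
$$
is defined for functions smooth near $\supp q$. It is bounded by the product of their $C^2$~norms on any fixed neighbourhood of that set. For functions smooth near~$\overline D$, it equals $(\mu,[\nabla\phi_2,\nabla\phi_1])$ by~\eqref{id1}.

\smallskip
{\it Step~2: Removal of the boundary condition}. Let $\Sigma'\ne\p D$ be a closed neighbourhood of~$\Sigma$ in~$\p D$, and let $|\phi|'=\max_{|\alpha|\le6}\sup_{\Sigma'}|\p^\alpha\phi|$. Choose $\chi_0,\chi_1\in C^\infty(\p D)$ such that $\chi_0=1$ on~$\Sigma$, $\supp\chi_0\subset\Sigma'$, $\supp\chi_1\subset\Gamma_0$, and $\int\chi_1=1$. If~$\phi$ is harmonic near~$\overline D$, let~$r$ be the harmonic function in~$D$ with zero mean such that
$$
\p_nr=\chi_0\p_n\phi-\chi_1\int_{\p D}\chi_0\p_n\phi.
$$
Then $\nabla(\phi-r)\in\EE$, and Schauder's estimates give $\|r\|_{C^5(\overline D)}\le C|\phi|'$. We extend~$r$ to~$\R^d$ with the same bound and apply~\eqref{dual} to the corrected functions. For any compact neighbourhood~$Q$ of $\supp q\cup\Sigma'$, this gives
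\begin{equation}\label{cross}
|\BB(\phi_1,\phi_2)|\le C_Q\bigl(|\phi_1|'\,\|\phi_2\|_{C^6(Q)}+\|\phi_1\|_{C^6(Q)}|\phi_2|'\bigr)
\end{equation}
for all complex $\phi_1,\phi_2$ harmonic near $\overline D\cup Q$.

\smallskip
{\it Step~3: Moving a pole inside}. Suppose that $\supp q$ meets~$D$. Join a point $x_1\notin\overline D$ to $\supp q$ by a path avoiding~$\Sigma'$. Stop the path just before it first hits $\supp q$, and take its endpoint as the origin. Then
$$
0<\rho_1:=\dist(0,\supp q)<\rho_2:=\dist(0,\Sigma').
$$
Take~$Q$ so thin that it avoids the stopped path and lies in $\{|x|\ge\rho_1'\}$, where $1/\rho_1'+1/\rho_2<2/\rho_1$. We use the pole-pushing form of Runge's theorem~\cite[Section~2.6]{AG}: if~$0$ and~$x_1$ lie in the same component of the complement of a compact set, then any function harmonic in $\R^d\setminus\{0\}$ is a uniform limit, on that set, of functions harmonic in $\R^d\setminus\{x_1\}$. Applying it on a slightly larger neighbourhood of~$Q$, we see that~\eqref{cross} holds for all $\phi_1,\phi_2$ harmonic in $\R^d\setminus\{0\}$.

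\smallskip
{\it Step~4: Harmonic exponentials}. Let $y=x/|x|^2$, let $k\in\R^d$, and let~$e$ be a unit vector orthogonal to~$k$. The Kelvin transforms
$$
\phi_{1,2}(x)=|x|^{2-d}\exp\bigl(\tfrac12(k\pm i|k|e)\cdot y\bigr)
$$
are harmonic for $x\ne0$. By~\eqref{cross}, there is $\rho_3>\rho_1$ such that $|\BB(\phi_1,\phi_2)|\le Ce^{|k|/\rho_3}$.

Set $a=\curl q$. Then $2\BB(\phi_1,\phi_2)=(a,\phi_1\nabla\phi_2-\phi_2\nabla\phi_1)$, and
$$
\phi_1\nabla\phi_2-\phi_2\nabla\phi_1=-i|k|\,|x|^{4-2d}e^{k\cdot y}\,y'(x)e.
$$
The Jacobian matrix~$y'(x)$ is symmetric, its inverse is $|x|^4y'(x)$, and $\dd x=|x|^{2d}\dd y$. Therefore
$$
2\BB(\phi_1,\phi_2)=-i|k|\,\bigl(\tilde a,e^{k\cdot y}e\bigr),\qquad\tilde a(y)=y'(x)^{-1}a(x),
$$
where the pairing is taken in the variable~$y$. The compactly supported distribution~$\tilde a$ is the pull-back of the one-form~$a$ under the inversion. As~$e$ is any unit vector orthogonal to~$k$, we obtain
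$$
|(\curl_y\tilde a,e^{k\cdot y})|=|k\times(\tilde a,e^{k\cdot y})|\le Ce^{|k|/\rho_3}\quad\mbox{for all }k\in\R^d.
$$
By Lemma~\ref{l-pw} of the Appendix, $\curl_y\tilde a=0$ for $|y|>1/\rho_3$. Since pull-back preserves closed forms and $q=0$ near the origin, we have $\curl a=0$ for $|x|<\rho_3$. Thus $\Delta q=-\curl a=0$ in that ball, and $q=0$ there by analyticity. This contradicts the inequality $\rho_3>\rho_1$.\qed

\subsection{Construction of the oscillating flow}
We prove Proposition~\ref{p-exp}.

\smallskip
{\it Step~1: Profiles}. Let $n=\nabla\rho$, and let~$\pi(x)$ be the point of~$\p D$ nearest to~$x$. Both are smooth in a collar $\{\rho<\rho_0\}$. Choose an open set~$\Gamma_1$ with $\Gamma_0\Subset\Gamma_1\Subset\Gamma$, and put $\Sigma_1=\p D\setminus\Gamma_1$. Fix $\chi\in C^\infty(\overline D)$ that equals~$1$ on~$\Sigma_1$ and is supported in $\{\rho<\rho_0,\ \pi(x)\notin\overline\Gamma_0\}$.

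An {\it interior profile\/} is a smooth function $a(t,\theta,x)$. A {\it layer profile\/} is a smooth function $b(t,\theta,x,z)$, $z\ge0$, that vanishes for $x\notin\supp\chi$ and decreases rapidly in~$z$ with all its derivatives. All profiles are trigonometric polynomials in~$\theta$, independent of~$\delta$, and are evaluated at $\theta=t/\delta^2$, $z=\rho(x)/\delta$. We write $O_i(\delta^k)$ and $O_l(\delta^k)$ for finite sums of interior and layer profiles multiplied by powers~$\delta^j$ with $j\ge k$. A layer profile multiplied by~$z$ or by an interior profile is again a layer profile, and
\begin{equation}\label{heat}
(\p_t-\nu\Delta)b=\delta^{-2}(\p_\theta-\nu\p_z^2)b+O_l(\delta^{-1}).
\end{equation}

Let~$a$ be a divergence-free interior profile tangent to~$\Sigma$, and let~$b$ be a layer profile such that $b\cdot n=0$ and $a+b|_{z=0}=0$ on~$\Sigma_1$. We correct $a+b$ so as to satisfy the constraints exactly. With $\tilde b=-\int_z^\infty b\,\dd z'$, we have
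$$
\delta\curl(\tilde b\times n)=b+\delta c,\qquad c=\curl_x(\tilde b\times n).
$$
The field $c|_{z=0}$ is a curl, so there is a harmonic interior profile~$q$ for which $\mu=(c|_{z=0}+\nabla q)|_{\p D}$ is tangent to~$\p D$. Define
$$
\CC(a,b)=a+\delta\curl(\tilde b\times n)+\delta\nabla q-\delta^2\curl\bigl(ze^{-z}\chi\,\mu(\pi x)\times n\bigr).
$$
The last term has boundary value $-\delta\chi\mu$. Hence $\CC(a,b)$ is divergence-free and vanishes on~$\Sigma_1$, and
\begin{equation}\label{corr}
\CC(a,b)=a+b+\delta\nabla q+O_l(\delta).
\end{equation}
On $\supp\chi$, the function $(a\cdot n)/\rho$ is smooth, and
\begin{equation}\label{normal}
\CC(a,b)\cdot n=\delta\bigl(z\,(a\cdot n)/\rho+c\cdot n+n\cdot\nabla q\bigr)+O_l(\delta^2).
\end{equation}
The factor~$\delta$ compensates the normal derivative of a layer profile, so that
\begin{equation}\label{conv}
B(\CC(a,b),b')=O_l(1)\quad\mbox{for any layer profile }b'.
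\end{equation}
If~$a$ is tangent to the whole boundary, we write $\CC(a)=\CC(a,-e^{-z}\chi\,a(\pi x))$.

Given a layer profile~$F$, put $F_\tau=F-(F\cdot n)n$. Let $b[F]$ be the layer profile solving $(\p_\theta-\nu\p_z^2)b=-F_\tau$ whose non-zero Fourier modes in~$\theta$ vanish at $z=0$. Its mean is determined by the decay in~$z$, and
$$
b[F]\bigr|_{z=0}=-\sigma[F],\qquad\sigma[F]=-\frac1\nu\int_0^\infty z\langle F_\tau\rangle\,\dd z.
$$
The normal part of~$F$ is absorbed by the pressure: taking the gradient of $\delta\int_z^\infty F\cdot n\,\dd z'$ shows that $(F\cdot n)n\equiv O_l(\delta)$.

\smallskip
{\it Step~2: The leading term and the slip}. The Stokes layer
$$
b^*=-\chi\Ree\sum_j2^j(\xi_j-i\eta_j)(t,\pi x)\exp\bigl(i4^j\theta-2^jz\sqrt{i/\nu}\,\bigr)
$$
satisfies $(\p_\theta-\nu\p_z^2)b^*=0$ and $b^*\cdot n=0$. Set $u_{(0)}=\delta^{-1}\CC(U,b^*)$. Its interior part is $\delta^{-1}U+U_1$, where $U_1=\nabla q$ is the gradient in~\eqref{corr}. By linearity, $\langle U_1\rangle=0$. A harmonic gradient solves the unforced equations, so~\eqref{heat} and~\eqref{conv} give
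$$
\RR(u_{(0)})\equiv-h+\delta^{-2}F_0+O_l(\delta^{-1}).
$$
The terms of~$F_0$ that are linear in the wave have zero mean. By~\eqref{normal}, at points $x\in\p D$ the remaining terms are
$$
\bigl((U+b^*)\cdot\nabla_x\bigr)b^*+(b^*\cdot\nabla)U+\bigl(z\,n\cdot\nabla(U\cdot n)+c\cdot n-c\cdot n|_{z=0}\bigr)\p_zb^*,
$$
where~$c$ corresponds to~$b^*$. Different frequencies do not interact in the mean. The $j$th frequency contributes a term $4^jG_j(t,x,2^jz)$, where~$G_j$ decays exponentially in its last argument. Moreover, $G_j$ is a quadratic form, with coefficients independent of~$j$, in $\xi_j,\eta_j$ and their first derivatives on~$\Sigma$. The powers of~$2$ disappear on integrating against $z\,\dd z$. Hence the tangential field $\sigma_0=\sigma[F_0]|_{\p D}$ satisfies
$$
\|\sigma_0(t)\|_{C^3}+\|\p_t\sigma_0(t)\|_{C^3}\le C|U|_\Sigma^2,
$$
with~$C$ independent of~$U$. We define $\sigma=\curl(\vartheta(\rho)\,\sigma_0(\pi x)\times n)$, where $\vartheta$ is smooth, $\vartheta(\rho)=\rho$ near zero, and $\vartheta(\rho)=0$ for $\rho\ge\rho_0/2$. This field has boundary value~$\sigma_0$ and obeys the stated bound.

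\smallskip
{\it Step~3: Higher orders}. Suppose that, for some $k\ge0$,
\begin{equation}\label{ind}
\RR(u_{(k)})\equiv\delta^kf_k+\delta^{k-2}F_k+O_i(\delta^{k+1})+O_l(\delta^{k-1}),
\end{equation}
with an interior profile~$f_k$ and a layer profile~$F_k$. This is true for $k=0$, with $f_0=-h$. We set
$$
u_{(k+1)}=u_{(k)}+\delta^k\CC(v_k,b[F_k])+\delta^{k+1}\CC(a_k)+\delta^{k+2}\CC(a_k'),\qquad a_k=-\Pi K_Yv_k.
$$
Here~$v_k$ is independent of~$\theta$ and equals~$\sigma[F_k]$ on~$\Sigma$, and~$a_k'$ takes values in~$H$. Both are chosen below.

The field~$u_{(k)}$ is a sum of fields $\delta^j\CC(\cdot,\cdot)$ with $j\ge-1$. By~\eqref{heat}--\eqref{conv}, the layer part of the residual therefore changes by $\delta^{k-2}(\p_\theta-\nu\p_z^2)b[F_k]+O_l(\delta^{k-1})$. The new layer residual is thus $O_l(\delta^{k-1})$ modulo gradients.

In the interior, we write the nonlinear term as $\curl u\times u$. Harmonic gradients then contribute only through its second factor. Modulo gradients, the new interior residual is
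$$
\delta^{k-1}(\p_\theta a_k+K_Uv_k)+\delta^k(\p_\theta a_k'+f_k')+O_i(\delta^{k+1}),
$$
where
$$
f_k'=f_k+K_Ua_k+K_{U_1}v_k+\p_tv_k-\nu\Delta v_k+N_k,
$$
with $N_0=K_{v_0}v_0$ and $N_k=K_{v_0}v_k+K_{v_k}v_0$ for $k\ge1$. The first bracket is a gradient by the definition of~$a_k$. By~\eqref{id3},
\begin{equation}\label{meaneq}
\langle f_k'\rangle\equiv\langle f_k\rangle+\p_tv_k-\nu\Delta v_k+K_Sv_k+N_k.
\end{equation}
For $k=0$, we take $v_0=v$, and the right-hand side is a gradient by~\eqref{cl}. For $k\ge1$, the requirement that it be a gradient is a linear Stokes system with smooth lower-order coefficients. We solve it with $\diver v_k=0$, $v_k|_{\p D}=\sigma[F_k]$, and $v_k(0)=0$. Finally, we put $a_k'=-\Pi\p_\theta^{-1}(f_k'-\langle f_k'\rangle)$. This gives~\eqref{ind} with $k+1$ in place of~$k$.

Consider a time interval on which $U$ and~$g_0$ vanish. By induction, all layer profiles and all $a_k,a_k'$ vanish on it, and $v_k=0$ on~$\p D$. Near $t=0$, we moreover have $u_{(k)}=v$ and $f_k\equiv0$ for $k\ge1$. The data of the linear problems thus vanish near $t=0$, so their solutions are smooth.

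\smallskip
{\it Step~4: Conclusion}. Take $u^\delta=u_{(6)}$. It vanishes on~$\Sigma_1$ at all times, and on the whole boundary for~$t$ near~$0$ and~$T$. Hence its boundary value belongs to~$\GG_T(\Gamma)$. Moreover, $u^\delta(0)=v(0)$ and $u^\delta(T)=v(T)+\sum_{k=1}^5\delta^kv_k(T)$. The last two bounds in~\eqref{res} follow from the form of~$u^\delta$ and from~\eqref{ind}. Finally, $\ell=\delta^{-1}b^*+O_l(1)+O_i(\delta)$, whence $|\rho\ell|\le|zb^*|+C\delta$. Since the frequencies are lacunary,
$$
|zb^*|\le C|U|_\Sigma\sum_{j\ge1}2^jz\exp\bigl(-2^jz/\sqrt{2\nu}\bigr)\le C'|U|_\Sigma,
$$
with~$C'$ independent of~$U$. This gives the first bound in~\eqref{res}.\qed

\subsection{Construction of the mean flow}
We prove Proposition~\ref{p-mean}. The choice $S=-\bar v$ is not available, since~$\bar v$ need not belong to~$\ZZ$. We first remove this obstacle by means of Hopf's extension.

\smallskip
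{\it Step~1: An ideal drift}. Given a small $\kappa_1>0$, put $W_0=E_{\kappa_1}\bar v\in C(J_T,H^1)$ and consider the problem
$$
\p_ty+\nu Ay+\Pi K_{W_0+\PP y}(\bar v+y)=0,\qquad y(0)=0.
$$
In this step, the constants depend on~$\bar v$, but not on~$\kappa_1$. By~\eqref{hopf} and the bound $\|\PP y\|_{L^\infty}\le C\|y\|$,
$$
\tfrac12\tfrac{\dd}{\dd t}\|y\|^2+\nu\|\nabla y\|^2\le C(1+\|\nabla y\|)\bigl(\kappa_1\|\nabla y\|+\|y\|^2\bigr).
$$
As long as $\|y\|\le1$, this gives $\frac{\dd}{\dd t}\|y\|^2+\nu\|\nabla y\|^2\le C(\kappa_1^2+\|y\|^2)$ for small~$\kappa_1$. Hence
\begin{equation}\label{ysmall}
\sup_t\|y\|^2+\int\|\nabla y\|^2\le C\kappa_1^2
\end{equation}
on the interval of existence of the local strong solution. The coefficient $W^*=W_0+\PP y$ is then bounded in~$L^6$. Regarding the equation as linear in~$y$, we see that~$\|y\|_1$ stays bounded, so that $y\in\YY_T$.

Put $v^*=\bar v+y$ and $S^*=W^*-v^*$. Then~$v^*$ solves~\eqref{cl} with $S=S^*$ and $\sigma=0$. By~\eqref{hopf} and~\eqref{flux}, we have $S^*\in C(J_T,\ZZ)$ and $\|W^*\|_*\le C\kappa_1$. By~\eqref{ysmall}, there is $T'\in[T-\tau,T]$ with $\|y(T')\|_1\le C\kappa_1\tau^{-1/2}$. We fix~$\kappa_1$ so that
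$$
\sup_t\|W^*\|_*+\sup_t\|y\|+\|y(T')\|_1\le\kappa/2.
$$

\smallskip
{\it Step~2: Approximation by the drift of a wave}. Let $\kappa_2>0$ be small. Using a partition of unity in time, choose finitely many smooth functions~$c_l(t)$ and fields $S_l\in\ZZ$ such that $\sup_t\|S^*-\sum c_lS_l\|_{L^6}\le\kappa_2$. Choose $\alpha\in C_0^\infty(0,T')$, with $0\le\alpha\le1$ and $\alpha=1$ on~$I$, such that $W''=(\alpha^2-1)S^*$ has norm at most~$\kappa_2$ in $L^4(J_{T'},L^6)$.

With these functions fixed, apply Proposition~\ref{p-dens} to each~$S_l$ with a sufficiently small tolerance. Replace each pair $(\xi,\eta)$ obtained for~$S_l$ by $(\alpha\xi,\alpha c_l\eta)$, and number all the pairs consecutively. The resulting wave and its slip satisfy
$$
\sup_t\|S-\alpha^2S^*\|_{L^6}\le2\kappa_2,\qquad|U|_\Sigma+\|\sigma\|_{\YY_{T'}}\le\kappa_2.
$$

We seek the solution of~\eqref{cl} in the form $v=v^*+\sigma+y'$, where $y'\in\YY_{T'}$ takes values in~$V$ and $y'(0)=0$. By~\eqref{bil}, the left-hand side of the projected equation is a smooth function of $(y',S-S^*,\sigma)\in\YY_{T'}\times L^4(J_{T'},L^6)\times\YY_{T'}$ with values in $L^2(J_{T'},H)$. Its derivative in~$y'$ at zero is
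$$
y'\mapsto\p_ty'+\nu Ay'+\Pi(K_{W^*}y'+K_{y'}v^*).
$$
This is an isomorphism by the standard $H^1$~estimate, since $W^*\in L^4(J_{T'},L^6)$ and $\nabla v^*\in L^4(J_{T'},L^3)$. The implicit function theorem gives a solution with $\|v-v^*\|_{\YY_{T'}}\le C\kappa_2$, where~$C$ is independent of~$\kappa_2$.

This solution is smooth for $t>0$. Near $t=0$, it coincides with the uncontrolled solution of~\eqref{ns}, so it is smooth on~$J_{T'}$. Setting $W'=W^*+(v-v^*)+(S-\alpha^2S^*)$, we obtain~\eqref{close} and~\eqref{split} for small~$\kappa_2$.\qed

\subsection{Proof of the main auxiliary result}
We prove Proposition~\ref{p-en} by adding two small correctors to the energy. In this subsection, $C$~may depend on $U$, $U_1$, and~$v$, but not on $\delta$, $\ell$, or~$w$. We write~$\mathsf r$ for any quantity bounded by
$$
C\delta^{1/6}\bigl((1+\|w\|)\|\nabla w\|^2+\|f\|\,\|w\|\bigr).
$$
Differential inequalities are understood in integrated form. By~\eqref{ener} and~\eqref{mult},
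\begin{equation}\label{e0}
\tfrac12\tfrac{\dd}{\dd t}\|w\|_-^2+\tfrac{7\nu}8\|\nabla w\|^2\le-\bigl(B(w,\delta^{-1}U+U_1+v),w\bigr)+(f,w).
\end{equation}

\smallskip
{\it Step~1: Removal of the singular term}. Let $P:L^2\to H$ be the orthogonal projection onto the eigenfunctions of~$A$ with eigenvalues not exceeding~$\delta^{-5/2}$. Put
$$
\Phi_1=\delta\,(B(Pw,Y),Pw),\qquad\varphi=PB(Pw,Y).
$$
The function~$Pw$ is absolutely continuous in time, and the matrix~$\nabla Y$ is symmetric. Since $\|w-Pw\|\le\delta^{5/4}\|\nabla w\|$, we get
\begin{equation}\label{e1}
\tfrac{\dd}{\dd t}\Phi_1=\delta^{-1}(B(w,U),w)+2\delta\,(\p_tw,\varphi)+\mathsf r.
\end{equation}

By the theorem of Fujita and Morimoto~\cite{FM}, the domain of~$A^s$ is $H\cap H^{2s}$ for $0<s<\frac14$. As~$\Pi$ is bounded in~$H^1$, it follows that $\|A^{1/6}\Pi B(Pw,Y)\|\le C\|\nabla w\|$. The definition of~$P$ now implies that
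\begin{gather*}
\|\nabla\varphi\|\le C\delta^{-5/6}\|\nabla w\|,\qquad\|\varphi-\Pi B(w,Y)\|\le C\delta^{5/12}\|\nabla w\|,\\
\|\varphi\|_{L^3}\le C\|\varphi\|^{1/2}\|\nabla\varphi\|^{1/2}\le C\delta^{-5/8}\|w\|.
\end{gather*}
We substitute~\eqref{pert} into $\delta(\p_tw,\varphi)$. By~\eqref{mult}, the viscous term and the terms containing $U_1+v+\ell$ are bounded by $C\delta\|\nabla w\|\,\|\nabla\varphi\|$. The nonlinear term is bounded by
$$
\delta\|w\|_{L^6}\|\nabla w\|\,\|\varphi\|_{L^3}\le C\delta^{3/8}\|w\|\,\|\nabla w\|^2.
$$
These terms, and the one containing~$f$, are therefore of type~$\mathsf r$. As $\curl U=0$, the remaining term is $-(K_Uw,\varphi)$ by~\eqref{id1}. Thus
\begin{equation}\label{e2}
2\delta\,(\p_tw,\varphi)=-2\bigl(K_Uw,\Pi B(w,Y)\bigr)+\mathsf r.
\end{equation}

\smallskip
{\it Step~2: The mean production of energy}. We claim that, for any fixed $w\in V$,
\begin{equation}\label{prod}
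2\bigl\langle(K_Uw,\Pi B(w,Y))\bigr\rangle=(B(w,S),w).
\end{equation}
Both sides are continuous on~$V$, so we may take $w\in\VV$. Then $[w,Y]\in\VV$, and~\eqref{id1} gives
$$
2\Pi B(w,Y)=\Pi K_Yw+[w,Y].
$$
The first term contributes $\frac12\langle\p_\theta\|\Pi K_Yw\|^2\rangle=0$. By~\eqref{id2} and~\eqref{id3}, the second contributes $\langle(K_YK_Uw,w)\rangle=(K_Sw,w)=(B(w,S),w)$. This proves~\eqref{prod}.

Consequently, the quadratic form
$$
Q(w)=(B(w,U_1),w)+2\bigl(K_Uw,\Pi B(w,Y)\bigr)-(B(w,S),w)
$$
has zero mean in~$\theta$. Relations \eqref{e0}--\eqref{e2} become
\begin{equation}\label{e3}
\tfrac{\dd}{\dd t}\bigl(\tfrac12\|w\|_-^2+\Phi_1\bigr)+\tfrac{7\nu}8\|\nabla w\|^2\le-(B(w,v+S),w)-Q(w)+(f,w)+\mathsf r.
\end{equation}

\smallskip
{\it Step~3: Removal of the bounded oscillating terms}. The form~$Q$ is given by a bounded operator from~$V$ to~$L^2$ that depends smoothly on $(t,\theta)$. This operator is compact from~$V$ to~$V'$. Hence there is a finite-dimensional spectral projection~$P_0$ of~$A$, independent of~$\delta$, such that
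$$
|Q(w)-Q(P_0w)|\le\tfrac\nu8\|\nabla w\|^2\quad\mbox{for all }t,\theta,w.
$$
Set $\Phi_2=\delta^2(\p_\theta^{-1}Q)(P_0w)$. By~\eqref{pert} and~\eqref{mult}, we have $\|\p_tP_0w\|\le C(\delta^{-1}\|\nabla w\|+\|w\|^2+\|f\|)$. Therefore $\frac{\dd}{\dd t}\Phi_2=Q(P_0w)+\mathsf r$.

Put $E=\frac12\|w\|_-^2+\Phi_1+\Phi_2$. For small~$\delta$, we have $\frac14\|w\|_-^2\le E\le\|w\|_-^2$. In~\eqref{e3}, we write $-(B(w,v+S),w)=(B(w,w),W'+W'')$. The part containing~$W'$ is at most $\frac\nu8\|\nabla w\|^2$, and the other part is estimated by~\eqref{ser}. As long as $\|w\|\le\delta^{-1/12}$ and~$\delta$ is small, we obtain
$$
\tfrac{\dd}{\dd t}E+\tfrac\nu4\|\nabla w\|^2\le C'\bigl(\|W''\|_{L^6}^4E+\|f\|^2\bigr),
$$
where~$C'$ depends only on~$D$ and~$\nu$. Gronwall's lemma and~\eqref{split} give~\eqref{key} with $C_0=C_0(D,\nu)$.

It remains to remove the restriction on~$\|w\|$. Take~$\delta$ so small that $2\sqrt{C_0}\,R\le\delta^{-1/12}$. If the restriction holds almost everywhere up to a time~$t_1$, then $\|w(t_1)\|_-\le\sqrt{C_0}\,R$. By~\eqref{ener}, we have $\limsup_{t\downarrow t_1}\|w(t)\|_-\le\|w(t_1)\|_-$, so the restriction persists beyond~$t_1$. It therefore holds on the whole interval.\qed

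\medskip
We shall also need the averaged equation itself, tested against a fixed field.

\begin{lemma}\label{l-test}
Under the hypotheses of Proposition~\ref{p-en}, let $f=0$ and $\varphi\in\VV$. There is a smooth $\VV$-valued function~$\psi(t)$, with $\|\psi-\varphi\|_{C^1(\overline D)}\le C\delta$, such that
\begin{equation}\label{test}
\Bigl|\frac{\dd}{\dd t}(w,\psi)+(\curl v\times w,\varphi)\Bigr|\le C_\varphi(1+\|w\|)\|\nabla w\|
\end{equation}
for small~$\delta$ and almost all~$t$ at which $W''(t)=0$. The number~$C_\varphi$ depends only on $\varphi$, $D$, and~$\nu$.
\end{lemma}

\begin{proof}
Set $\psi=\varphi+\delta\psi_1+\delta^2\psi_2$, where
$$
\psi_1=-[Y,\varphi],\qquad\psi_2=\p_\theta^{-1}\bigl([S,\varphi]-[U,\psi_1]-[U_1,\varphi]\bigr).
$$
The last bracket has zero mean by~\eqref{id3}, and all these fields belong to~$\VV$. By~\eqref{pert}, \eqref{id1},  and~\eqref{id2},
\begin{align*}
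\frac{\dd}{\dd t}(w,\psi)&=\Bigl(w,\frac{\dd\psi}{\dd t}+[\delta^{-1}U+U_1,\psi]\Bigr)-(K_vw+K_wv,\psi)\\
&\quad-\nu(\nabla w,\nabla\psi)-\bigl(B(w,w)+B(\ell,w)+B(w,\ell),\psi\bigr).
\end{align*}
The first term on the right equals $(w,[S,\varphi])=-(K_Sw,\varphi)$ up to an error of size $C\delta\|w\|$. Thus the terms that are not $O(\delta)$ are $-(K_wv,\varphi)$, $-(K_{v+S}w,\varphi)$, and the second line with~$\varphi$ in place of~$\psi$. Since $v+S=W'$, and $\|W'\|_*$ and~$\|\ell\|_*$ do not exceed~$\nu/8$, we obtain~\eqref{test}.
\end{proof}

\subsection{Completion of the proof}
We now prove Theorem~\ref{t1}, assuming that $\e\le1$.

\smallskip
{\it Step~1: Reductions}. We take $g=0$ on a short initial interval. By~\eqref{ws}, perturbations grow on it by a factor of at most~$2$. After this interval, we may assume that the uncontrolled solution issued from~$\hat u_0$ is smooth up to $t=0$.

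Similarly, suppose that a state is sufficiently close to~$u_1$ in~$V$ at a time~$T'$ sufficiently close to~$T$. Then the uncontrolled solution is strong on $[T',T]$, stays close to~$u_1$, and amplifies perturbations by a factor of at most~$2$. Both statements are stable under small changes of the data. Changing~$R$ and~$\e$, it thus suffices to prove the theorem with~$T$ replaced by some $T'\in[T-\tau_0,T]$, where $\tau_0>0$ is given.

\smallskip
{\it Step~2: Choice of the Stokes flow}. Put $M=160\,C_0^2/(T\e^2)$, and let~$N$ be given by Lemma~\ref{l-res}. Let $\eta>0$ be a small number, depending only on $N$, $D$, and~$\nu$, which will be fixed in Step~4.

Choose $\tau_1=T/(4n)$, with~$n$ an integer, so small that $\|e^{-\nu tA}\zeta-\zeta\|\le\eta/2$ for $t\le\tau_1$. Divide $[0,T/2]$ into~$2n$ intervals of length~$\tau_1$. We construct a solution~$v^1$ of the unforced Stokes system with $v^1(0)=0$ as follows. On each odd interval, Lemma~\ref{l-st} is used to steer it to within~$\eta/2$ of~$\zeta$ in~$L^2$. On each even interval, it evolves freely. The union~$I$ of the closed even intervals has measure~$T/4$, and $\|v^1(t)-\zeta\|\le\eta$ for $t\in I$.

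Fix a smooth function $0\le\beta\le1$, supported in~$I$, such that $\int\beta^2\ge T/8$. Let~$v^0$ be the uncontrolled Stokes solution with force~$h$ and initial state~$\hat u_0$. Choose~$\lambda$ so large that
\begin{equation}\label{lam}
\lambda\eta\ge2+\sqrt{C_0}\,R+\sup_t|\beta'|+\sup_t\|v^0\|.
\end{equation}
Set $\bar v=v^0+\lambda v^1$ on $[0,T/2]$. On $[T/2,T]$, use Lemma~\ref{l-st} to continue~$\bar v$ so that $\|\bar v(T)-u_1\|_1<\e/2$. Finally, choose $\tau<\min(\tau_0,T/4)$ such that the boundary value of~$\bar v$ vanishes on $[T-2\tau,T]$ and $\|\bar v(t)-u_1\|_1<\e/2$ on $[T-\tau,T]$.

\smallskip
{\it Step~3: The reference solution}. Apply Proposition~\ref{p-mean} with $\kappa\le\min(\e/4,\nu/8)$ so small that $C_1\kappa\le\nu/16$. This yields $T'$, $U$, and~$v$. Let~$u^\delta$ be given by Proposition~\ref{p-exp}, and {\it define the control~$g$ as the boundary value of~$u^\delta$}. From now on, only~$\delta$ varies.

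The local strong solution issued from~$\hat u_0$ has the form $\hat u=u^\delta+r$. Here~$r$ is a perturbation of~$u^\delta$ with $r(0)=0$ and source $f=-\Pi\RR(u^\delta)$. By~\eqref{res} and Proposition~\ref{p-en}, we have $\int\|\nabla r\|^2\le C\delta^8$. Multiplying~\eqref{pert} by~$Ar$ and using~\eqref{res} again, we obtain
$$
\tfrac{\dd}{\dd t}\|\nabla r\|^2\le C\bigl(\delta^{-4}\|\nabla r\|^2+\|\nabla r\|^6+\delta^8\bigr).
$$
Hence $\|\nabla r\|^2\le C\delta^4$ as long as $\|\nabla r\|\le1$. For small~$\delta$, the solution is therefore strong on~$J_{T'}$, satisfies $\|\hat u(T')-u_1\|_1<\e$, and has the form~\eqref{form} with $\sup_t\|\ell\|_*<\nu/8$.

For fixed~$\delta$, these are open conditions in~$\YY_{T'}$. They remain true, with the same control, for initial states and forces in a neighbourhood~$O$ of $(\hat u_0,h)$. The next step uses only the form of~$\hat u$, so it applies throughout~$O$.

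\smallskip
{\it Step~4: Contraction}. Let~$w$ be a perturbation of~$\hat u$ with $\|w(0)\|_-\le R$. By Proposition~\ref{p-en},
\begin{equation}\label{apr}
\sup_t\|w\|\le\sqrt{C_0}\,R,\qquad\int_0^{T'}\|\nabla w\|^2\le C_0\|w(0)\|_-^2.
\end{equation}
For $j\le N$, let~$\psi^j$ be the function given by Lemma~\ref{l-test} for~$\varphi_j$. Define
$$
\tilde w=w+\sum_{j=1}^N(w,\psi^j-\varphi_j)\varphi_j,\qquad y=\beta\tilde w.
$$
Then $(\tilde w,\varphi_j)=(w,\psi^j)$ and $\|\tilde w-w\|_1\le C\delta\|w\|$.

By~\eqref{close}, we have $\|v-\lambda\zeta\|\le1+\|v^0\|+\lambda\eta$ on~$I$. An integration by parts gives
$$
|(\curl v\times w-\lambda Lw,\varphi_j)|=|(v-\lambda\zeta,\curl(w\times\varphi_j))|\le C_{\varphi_j}\|v-\lambda\zeta\|\,\|\nabla w\|.
$$
We combine this with~\eqref{test}, \eqref{lam}, and~\eqref{apr}. For small~$\delta$, the result is
$$
\Bigl|\frac{\dd}{\dd t}(y,\varphi_j)+\lambda(Ly,\varphi_j)\Bigr|\le C_N\lambda\eta\,\|\nabla w\|,\qquad j\le N,
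$$
where~$C_N$ depends only on $N$, $D$, and~$\nu$. We may therefore fix $\eta=(NC_N)^{-1}$ in Step~2.

Extend~$y$ by zero to all $t\in\R$. Apply~\eqref{hautus} to its Fourier transform in time, taking for~$\omega$ the frequency divided by~$\lambda$. Plancherel's theorem gives
$$
M\int\|y\|^2\le\int\|\nabla y\|^2+\frac N{\lambda^2}\sum_{j=1}^N\int\Bigl|\frac{\dd}{\dd t}(y,\varphi_j)+\lambda(Ly,\varphi_j)\Bigr|^2\le5\int_0^{T'}\|\nabla w\|^2,
$$
since $\|\nabla y\|\le2\|\nabla w\|$ for small~$\delta$. Also, $\|y\|\ge\frac12\beta\|w\|$. By~\eqref{apr} and the inequality $\int\beta^2\ge T/8$, there is a time $s\in I$ such that
$$
\|w(s)\|_-^2\le\frac{160\,C_0}{MT}\|w(0)\|_-^2=\frac{\e^2}{C_0}\|w(0)\|_-^2.
$$
Proposition~\ref{p-en} on $[s,T']$ now gives $\|w(T')\|_-\le\e\|w(0)\|_-$. Theorem~\ref{t1}, and with it the Main Theorem, is proved.\qed

\section{Appendix: three linear lemmas}

\subsection{Proof of Lemma~\ref{l-st}}
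By linearity, we may assume that the force and the initial state are zero. The Stokes semigroup at a positive time maps~$H$ continuously onto a dense subspace of~$V$. It therefore suffices to prove density in~$H$, for an arbitrary~$T$.

Let $\varphi_T\in H$ be orthogonal to all reachable states. Let $(\varphi,p)$ solve the backward Stokes system with zero boundary value and $\varphi(T)=\varphi_T$; it is smooth for $t<T$. By Green's formula, $\nu\p_n\varphi-pn$ is orthogonal to~$\GG_T(\Gamma_0)$. After adding a function of time to~$p$, this field vanishes on $(0,T)\times\Gamma_0$.

Attach to~$D$ a small ball centred on~$\Gamma_0$. The extension of $(\varphi,p)$ by zero solves the backward Stokes system in the enlarged domain. Its vorticity solves the backward heat equation, is analytic in~$x$, and vanishes on an open set. Hence it is zero. Then~$\varphi(t)$ is harmonic and vanishes on an open set, so that $\varphi=0$ and $\varphi_T=0$.\qed

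\subsection{Proof of Lemma~\ref{l-res}}
If the lemma is false, there are $w_N$ and~$\omega_N$ such that $\|w_N\|=1$, $\|\nabla w_N\|^2\le M$, and $(Lw_N+i\omega_Nw_N,\varphi_j)\to0$ for each~$j$. Along a subsequence, $w_N\to w$ in~$L^2$, with $w\in V$ and $\|w\|=1$. Some $(w,\varphi_j)$ is non-zero, so the~$\omega_N$ are bounded, and we may assume that $\omega_N\to\omega$. Thus $\Pi Lw+i\omega w=0$, and
$$
\curl(Lw)+i\omega\curl w=0\quad\mbox{in }D.
$$
This equation is of first order and $w\in H_0^1$, so it holds in~$\R^d$ for the extension of~$w$ by zero. We pass to the Fourier transform, which satisfies $k\cdot\hat w=0$.

For $d=3$, the equation is $\p_3w=i\omega\curl w$, which implies that $(k_3^2-\omega^2|k|^2)\hat w=0$. For $d=2$, it is $w_1+i\omega(\p_1w_2-\p_2w_1)=0$, which implies that $(k_2+\omega|k|^2)\hat w=0$. In both cases, the polynomial factor is non-zero almost everywhere. Hence $w=0$, a contradiction.\qed

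\subsection{A support theorem}
\begin{lemma}\label{l-pw}
Let~$f$ be a compactly supported distribution on~$\R^d$ such that $|(f,e^{k\cdot y})|\le Ce^{r|k|}$ for all $k\in\R^d$. Then $\supp f\subset\{|y|\le r\}$.
\end{lemma}

\begin{proof}
Mollification increases~$r$ by an arbitrarily small amount, so we may assume that~$f$ is smooth. For a unit vector~$e$, the entire function $s\mapsto\int f(y)\exp(s\,e\cdot y)\,\dd y$ has exponential type. It is bounded on the imaginary axis and is $O(e^{r|s|})$ on the real axis. By the Phragm\'en--Lindel\"of principle, it is $O(e^{r|\Ree s|})$ in the whole plane. The Paley--Wiener theorem shows that~$f$ has zero integral over each hyperplane $\{e\cdot y=c\}$ with $|c|>r$. By Helgason's support theorem~\cite[Section~I.2]{Hel}, a compactly supported continuous function with this property for all~$e$ vanishes for $|y|>r$.
\end{proof}

\end{document}
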